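\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{step}{Step}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Partial regularity on hypersurfaces]{Partial regularity on hypersurfaces for fully nonlinear uniformly parabolic and elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{partial regularity, fully nonlinear equations, viscosity solutions, unrectifiability}
\subjclass[2020]{35B65, 35K55, 35J60, 35D40}

\begin{document}

\begin{abstract}
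Viscosity solutions of a nonconvex uniformly parabolic equation with a $C^1$ operator are known to be classical outside a closed set of small positive codimension. We prove that partial regularity persists on every hypersurface and at every time. If the derivative of the operator has a scale-invariant modulus of continuity, the singular set of any solution meets each $C^1$ hypersurface of $\R^d$ in a set of dimension at most $d-1-\eps$. It is therefore purely $(d-1)$-unrectifiable, whatever the ellipticity ratio. Under the usual uniform continuity assumption, the same holds for solutions with bounded Hessian, and in dimension three the singular set of an arbitrary solution contains no piece of a surface. The results are new for elliptic equations as well.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and statement}

We study the shape of the singular set of a viscosity solution of
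\begin{equation}\label{eq}
\partial_tu=F(D^2u)\quad\text{in an open set }\Omega\subseteq\R^d\times\R,
\end{equation}
where $F$ is uniformly elliptic but neither convex nor concave. Solutions of $F(D^2u)=0$ are included as stationary solutions. A point is \emph{regular} if $\partial_tu$ and $D^2u$ exist and are continuous near it. The remaining points form the \emph{singular set} $\Sigma$. We write $\Sigma_t\subseteq\Omega_t\subseteq\R^d$ for the slices at time $t$.

For $d\le2$ there are no singular points, by Nirenberg \cite{Ni} and Andrews \cite{An}, so we take $d\ge3$. Singular solutions were found by Nadirashvili and Vl\u adu\c t \cite{NV} in dimension twelve, by Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV} in dimension five, and recently by Kim \cite{Kim} in dimension four. When $DF$ is uniformly continuous, Armstrong, Silvestre and Smart \cite{ASS} showed that the elliptic singular set has dimension at most $d-\eps$, and Daniel \cite{Da} obtained the parabolic bound $d+1-\eps$. Chu \cite{Chu} has shown that some smoothness of $F$ is needed. Without it, any compact nowhere dense subset of a ball in $\R^5$, a sphere for instance, can lie in the singular set of a $C^{1,1}$ solution.

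The theorems of \cite{ASS,Da} control only the size of $\Sigma$. Their exponent comes from the $W^{2,\eps}$ estimate and degenerates with the ellipticity ratio. They therefore leave open the most basic scenario, that of a solution which is singular along an interface. Fubini's theorem gives information on almost every hyperplane of a parallel family, but none on a given one. We prove partial regularity on every hypersurface.

The hypotheses are stated in Section~\ref{s:hyp}. Condition (F1) is uniform ellipticity, and (F2) is the uniform continuity of $DF$ assumed in \cite{ASS,Da}. Condition (F3) is the scale-invariant form of (F2). It holds, for example, if $|D^2F(M)|\le C/(1+|M|)$, or if $F$ is $C^1$ and positively homogeneous of degree one outside a bounded set.

\begin{theorem}\label{t:main}
Let $F$ satisfy \textup{(F1)} and \textup{(F3)}. There is $\eps>0$, depending only on $d,\lambda,\Lambda,\omega$, such that for every viscosity solution $u\in C(\Omega)$ of \eqref{eq}, every time $t$ and every $C^1$ hypersurface $\Gamma\subset\R^d$,
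\[
\dim_{\cH}(\Sigma_t\cap\Gamma)\le d-1-\eps .
\]
\end{theorem}

No bound on the Hessian is assumed. To state what we can prove under (F2) alone, we define, for $k=1,2$,
\[
E_k(w;x,r):=r^{-2}\min_{\deg P\le k}\ \sup_{B_r(x)}|w-P|,
\]
where $P$ ranges over polynomials. The quantity $E_2$ is bounded if $D^2w$ is bounded.

\begin{theorem}\label{t:second}
Let $F$ satisfy \textup{(F1)} and \textup{(F2)}, and let $u,t,\Gamma$ be as above.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $N$ there is $\eps_N>0$, depending only on $N,d,\lambda,\Lambda,\omega$, such that
\[
\dim_{\cH}\Big\{x\in\Sigma_t\cap\Gamma:\ \limsup_{r\to0}E_2(u(\cdot,t);x,r)<N\Big\}\le d-1-\eps_N .
\]
In particular, at $\cH^{d-1}$-almost every $x\in\Gamma\cap\Omega_t$, either $(x,t)$ is regular or this upper limit is infinite.
\item If $d=3$, then $\Sigma_t\cap\Gamma$ is nowhere dense in $\Gamma$.
\end{enumerate}
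\end{theorem}

The following consequences do not depend on the value of the ellipticity ratio. To our knowledge, they are the first restrictions of this kind on the geometry of the singular set.

\begin{cor}\label{c:geom}
Assume \textup{(F1)} and \textup{(F2)}. Assume also that \textup{(F3)} holds, or that the solutions considered have locally bounded Hessians.
\begin{enumerate}[label=\textup{(\alph*)}]
\item At every time, $\Sigma_t$ is purely $(d-1)$-unrectifiable.
\item If $\Omega_t$ is connected and $\Sigma_t$ has $\sigma$-finite $\cH^{d-1}$ measure, then $\Omega_t\setminus\Sigma_t$ is connected.
\item Let $F\in C^{1,1}_{\rm loc}$, let $u\not\equiv\tilde u$ solve $F(D^2u)=0$ in a connected open set $U$, and suppose that the interior $W$ of $\{u=\tilde u\}$ is nonempty. Then $U\cap\partial W$ is purely $(d-1)$-unrectifiable and is not of $\sigma$-finite $\cH^{d-1}$ measure.
\end{enumerate}
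\end{cor}

Armstrong and Silvestre \cite{AS} proved unique continuation when one of the two solutions is zero. Part (c) concerns two solutions which may both be singular. It shows that they cannot separate across a rectifiable interface.

The proofs in \cite{ASS,Da} find quadratic approximations through the $W^{3,\eps}$ estimate. That estimate concerns Lebesgue measure and ignores a hypersurface. Our substitute is the next theorem, which needs no smoothness of the operator. Put $H:=\{x_d=0\}$. An \emph{$H$-ball} in $U$ is a ball centered on $H$ whose closure lies in $U$.

\begin{theorem}[Quadratic approximation along a hyperplane]\label{t:rigid}
Let $G$ satisfy \textup{(F1)}, and let $h$ solve $G(D^2h)=0$ in $B_1$, with $|h|\le1$. At least one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\theta>0$ there are an $H$-ball $B_r(x)$ in $B_1$ and a quadratic polynomial $P$ such that
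$\sup_{B_r(x)}|h-P|<\theta\,|D^2P|\,r^2$.
\item There is an affine function $\ell$ such that $|h-\ell|\le C|x_d|^{2+\beta}$ in $B_{1/2}$.
\end{enumerate}
The constants $C,\beta>0$ are universal.
\end{theorem}

The main difficulty is to control all $d$ first derivatives at the same point of $H$. In the interior one intersects sets of large measure. On $H$, a contact argument gives points where any one derivative is differentiable, but it gives no lower bound for the measure of these points, so the sets cannot be intersected. We apply the contact argument to the normal derivative only. At a contact point, every blow-up is a quadratic polynomial plus a solution in $d-1$ variables. This solution lives on $H$ itself, where the interior theory is available again.

Several ingredients come from earlier work. The combination of Krylov's boundary estimate for the derivatives with Savin's theorem on flat solutions \cite{Sa} is due to Armstrong and Silvestre \cite{AS}; see also Silvestre and Sirakov \cite{SS}. In those papers the derivatives are controlled by prescribed data on the hypersurface, whereas here there are none. Restricting the equation to a hyperplane on which the normal derivative is known is a device from the Neumann problem; see \cite{CM}. Proposition~\ref{p:contact} is modeled on Caffarelli's lemma on linear behavior at boundary points \cite[Lemma~11.17]{CS}. The reduction to time slices is that of Andrews \cite{An}, and the dimension estimate uses the mean porosity of Koskela and Rohde \cite{KR}.

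Three questions are not settled here. We do not know whether (F3) can be replaced by (F2) in Theorem~\ref{t:main}. We do not know whether the size assumption in Corollary~\ref{c:geom}(b) can be dropped, since we do not exclude separating sets that are far from flat at all scales. Finally, we do not improve the known bound for the dimension of $\Sigma$ itself.

\medskip
\textbf{Structure of the article:} Section~\ref{s:prelim} collects the tools and deduces Theorems~\ref{t:main} and~\ref{t:second} and Corollary~\ref{c:geom} from Theorem~\ref{t:rigid} and Proposition~\ref{p:inf}. Section~\ref{s:contact} contains the contact argument, the splitting of blow-ups and Proposition~\ref{p:inf}. Theorem~\ref{t:rigid} is proved in Section~\ref{s:rigid}. The last two sections use only the classical facts listed in Proposition~\ref{p:ell}.

\section{Preliminaries and proof of the partial regularity results}\label{s:prelim}

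\subsection{Hypotheses and notation}\label{s:hyp}

Symmetric matrices carry the operator norm, and $DF(M)$ carries the dual norm. Fix $0<\lambda\le\Lambda$ and a nondecreasing function $\omega$ with $\omega(0+)=0$. Our operators are increasing in the matrix, which is opposite to the sign convention of \cite{ASS,Da}.
\begin{enumerate}[label=(F\arabic*)]
\item $\lambda\tr N\le F(M+N)-F(M)\le\Lambda\tr N$ for all $M$ and all $N\ge0$.
\item $F\in C^1$ and $|DF(M+N)-DF(M)|\le\omega(|N|)$ for all $M,N$.
\item $F\in C^1$ and $|DF(M+N)-DF(M)|\le\omega\big(|N|/(1+|M|)\big)$ for all $M,N$.
\end{enumerate}
Clearly (F3) implies (F2). An operator is called \emph{elliptic} if it satisfies (F1). A constant is \emph{universal} if it depends only on $d,\lambda,\Lambda$. Equations and inequalities such as $|G(D^2h)|\le\eta$ are meant in the viscosity sense.

The Pucci operators $\cP^+(M)$ and $\cP^-(M)$ are the supremum and the infimum of $\tr(AM)$ over $\lambda I\le A\le\Lambda I$. The class $\cS(U)$ consists of the continuous functions with $\cP^-(D^2v)\le0\le\cP^+(D^2v)$ in $U$. We write $x=(x',x_d)$ and $B_r^+=B_r\cap\{x_d>0\}$, and $B_r'$ denotes a ball of $\R^{d-1}$. A function $w$ has a \emph{quadratic expansion} at $x$ if $w(y)-P(y)=o(|y-x|^2)$ for some polynomial $P$ of degree at most two.

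The quantities $E_k$ are continuous in $w$ and in $x$. If $\deg P\le k$ and $h=(w-P)(x+r\,\cdot)/(\mu r^2)$, then
\begin{equation}\label{scale}
E_k(h;y,s)=\mu^{-1}E_k(w;x+ry,rs).
\end{equation}

\subsection{Preliminaries}

We use the Harnack inequality, the interior H\"older estimate, the ABP estimate and the stability of viscosity solutions as in \cite{CC}. We also need the following standard facts.

\begin{prop}\label{p:ell}
Let $G$ and $G_k$ be elliptic.
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item If $|G(D^2h)|\le\eta$ and $|h-P|\le ar^2$ in $B_r(x)$, with $P$ quadratic, then $|G(D^2P)|\le\eta+Ca$. If $|G_k(D^2h_k)|\le\eta_k\to0$ in $B_1$ and the $h_k$ are uniformly bounded, then a subsequence converges locally uniformly to a solution of an elliptic equation $G_\infty(D^2h)=0$.
\item If $G(D^2h)=0$ and $|h|\le1$ in $B_1$, then $h$ has universal interior $C^{1,\alpha}$ bounds, each $\partial_eh$ belongs to $\cS(B_1)$, and $h$ has a quadratic expansion almost everywhere. In two variables, $E_2(h;0,s)\le Cs^\alpha$ for $s\le1/2$, with universal $C,\alpha>0$.
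\item Let $V$ be continuous on $\overline{B_1^+}$. If $\cP^+(D^2V)\ge0$ in $B_1^+$ and $V\le0$ on $H$, then $V\le C(\sup V^+)\,x_d$ in $B^+_{1/2}$. If $\cP^-(D^2V)\le0$ and $V\ge0$ in $B_1^+$, and $V\ge1$ on a ball $B\subset B_1^+$, then $V\ge c\,x_d$ in $B_{1/2}^+$, where $c>0$ depends only on $B,d,\lambda,\Lambda$.
\item If $v\in\cS(B_1^+)$ is continuous on $\overline{B_1^+}$ and vanishes on $H$, there is $a\in\R$ with $|v(x)-ax_d|\le C|x|^{1+\beta}\sup|v|$ in $B^+_{1/2}$. Here $C,\beta>0$ are universal.
\end{enumerate}
\end{prop}

The first part of (E1) follows by touching $h$ with translates of $P\pm3a|\cdot-x|^2$. It bounds $G_k(0)$, and then the H\"older estimate and stability give the second part. For (E2) see \cite[Section~5.3]{CC}, \cite{Tr}, and \cite{Ni} or \cite[Chapter~4]{FR}. The statements in (E3) come from the usual radial barriers and the weak Harnack inequality. Item (E4) is Krylov's boundary estimate; see \cite{SS}.

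\begin{prop}\label{p:par}
Let $u$ solve \eqref{eq}, with $F$ elliptic.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item The derivative $\partial_tu$ exists and is locally $C^{0,\gamma}$ in the parabolic metric, with $\gamma\in(0,1)$ universal. For each $t$, the slice $w=u(\cdot,t)$ solves $F(D^2w)=\partial_tu(\cdot,t)$.
\item Suppose that \textup{(F2)} holds, $F(0)=0$, $\Omega=B_1\times(-1,0)$ and $\alpha\in(0,1)$. If $\sup|u|$ is smaller than a constant depending only on $\alpha,d,\lambda,\Lambda,\omega$, then $u\in C^{2,\alpha}(B_{1/2}\times(-1/4,0))$.
\end{enumerate}
\end{prop}

For (P1) see \cite[Theorem~2.3 and Section~4]{Si}. Item (P2) is Wang's theorem \cite{Wa}, in the form stated in \cite{Da}. It implies that $u\in C^{2,\alpha}_{\rm loc}(\Omega\setminus\Sigma)$ for all $\alpha<1$.

For the rest of this section we fix $(x_*,t_*)\in\Omega$ and set
\[
w:=u(\cdot,t_*),\qquad f:=\partial_tu(\cdot,t_*),\qquad\text{so that }F(D^2w)=f .
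\]
The radius $r_*>0$ may depend on $u$ and on the point, and it will be decreased finitely many times. The next lemma is a version of the flatness theorems of \cite{Sa,dPT}. We prove it because we need a threshold that grows with the Hessian.

\begin{lemma}\label{l:flat}
Set $L(M):=1$ under \textup{(F2)}, and $L(M):=1+|M|$ under \textup{(F3)}. There are $\theta_0\in(0,1)$, depending only on $d,\lambda,\Lambda,\omega$, and $r_*>0$ with the following property. If $x\in B_{2r_*}(x_*)$, $r\le r_*$, and $P$ is a quadratic polynomial with
\[
\sup_{B_r(x)}|w-P|\le\theta_0L(D^2P)\,r^2,
\]
then $B_{r/2}(x)\cap\Sigma_{t_*}=\emptyset$. In particular,
\begin{equation}\label{lower}
E_2(w;x,r)\ge\theta_0\quad\text{for }x\in\Sigma_{t_*}\cap B_{2r_*}(x_*)\text{ and }r\le r_* .
\end{equation}
\end{lemma}

\begin{proof}
There are universal $\kappa,\sigma\in(0,1)$ and $C$ for which the following holds. Let $G$ be elliptic and $\lambda I\le A\le\Lambda I$, and suppose that
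\[
|G(N)-G(0)-\tr(AN)|\le\kappa\ \text{ for }|N|\le1/\kappa,\qquad |G(D^2z)|\le\kappa\ \text{ and }\ |z|\le1\ \text{ in }B_1 .
\]
Then there is a quadratic $Q$, with coefficients bounded by $C$, such that $|z-Q|\le\sigma^{2+\gamma}$ in $B_\sigma$. Indeed, by (E1), a limit as $\kappa\to0$ solves $\tr(AD^2z)=c$ with $|c|\le C$. It thus has a universal interior $C^3$ bound, and it suffices to fix $\sigma$ with $C\sigma^3\le\sigma^{2+\gamma}/2$.

Let $y\in B_{r/2}(x)$, and put $L=L(D^2P)$, $s_k=\sigma^kr/2$, $a_k=4\theta_0L\sigma^{k\gamma}$ and $P_0=P$. We construct quadratics $P_k$ with
\[
|w-P_k|\le a_ks_k^2\ \text{ in }B_{s_k}(y),\qquad |D^2P_{k+1}-D^2P_k|\le Ca_k .
\]
Given $P_k$, set
\[
z=\frac{(w-P_k)(y+s_k\,\cdot)}{a_ks_k^2},\qquad G(N)=\frac{F(D^2P_k+a_kN)-f(y)}{a_k}.
\]
Then $|G(D^2z)|\le[f]_{\gamma}\,r^\gamma/\theta_0$. For $|N|\le1/\kappa$ we also have $|DG(N)-DF(D^2P)|\le\omega(C\theta_0/\kappa)$. Choose $\theta_0$ so that the latter is at most $\kappa^2$, and then $r_*$ so that the former is at most $\kappa$. The preceding paragraph gives $Q$, and we take $P_{k+1}=P_k+a_ks_k^2Q((\cdot-y)/s_k)$.

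The $P_k$ converge to a quadratic $P_\infty$ with $w-P_\infty=O(|\cdot-y|^{2+\gamma})$, and (E1) gives $F(D^2P_\infty)=f(y)$. By (P1),
\[
u(\xi,t)-P_\infty(\xi)-f(y)(t-t_*)=O(s^{2+\gamma})\quad\text{for }|\xi-y|<s,\ |t-t_*|<s^2 .
\]
The left side solves \eqref{eq} for the operator $F(D^2P_\infty+\cdot)-f(y)$. For small $s$ we apply (P2), rescaled to the cylinder of radius $s$ whose top is centered at $(y,t_*+s^2/8)$. It follows that $(y,t_*)$ is regular.
\end{proof}

The following lemma is a form of the theorem of Koskela and Rohde \cite{KR}. We include a proof for completeness.

\begin{lemma}\label{l:porous}
Let $A\subset\R^m$ be bounded, let $\sigma,\eta,c\in(0,1)$ and $r_0,K>0$, and put $r_j=\sigma^jr_0$. Suppose that, for every $x\in A$ and $k\ge1$, at least $ck-K$ of the indices $0\le j<k$ admit a point $y$ with $|y-x|\le r_j$ and $B_{\eta r_j}(y)\cap A=\emptyset$. Then $\dim_{\cH}A\le m-\eps$, where $\eps>0$ depends only on $m,\sigma,\eta,c$.
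\end{lemma}

\begin{proof}
Take the Whitney cubes $Q$ of $\R^m\setminus\overline A$, for which $\diam Q\le\dist(Q,A)\le4\diam Q$. Keep those with $\diam Q\le r_0$. Their union $O$ is bounded. A point $y$ as in the statement lies in a cube with $\eta r_j/5\le\diam Q\le r_j$. Hence $B_{r_j}(x)$ is contained in the dilated cube $bQ$, where $b=b(m,\eta)$. A given cube arises from at most $b'=b'(\sigma,\eta)$ indices $j$. Thus $n:=\sum_Q\mathbf 1_{bQ}$ is at least $(ck-K)/b'$ on the $r_k$-neighborhood of $A$.

Let $\mathcal M$ be the uncentered maximal operator over cubes. For $p\ge2$ and $\varphi\ge0$,
\[
\int n\varphi\le b^m\int_O\mathcal M\varphi\le Cp\,|O|^{1/p}\|\varphi\|_{L^{p/(p-1)}} .
\]
Therefore $\|n\|_{L^p}\le Cp|O|^{1/p}$, and this is clear for $p=1$ too. Summing the exponential series gives $\int(e^{c_1n}-1)<\infty$ for some $c_1=c_1(m,\eta)>0$. By Chebyshev's inequality, the $r_k$-neighborhood of $A$ has measure $O(e^{-c_1ck/b'})=O(r_k^\eps)$.
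\end{proof}

All our dimension bounds are local. We may thus assume that $x_*\in\Gamma$ and, after a rotation, that $\Gamma$ is near $x_*$ the graph of a $C^1$ function $g$ with $Dg(x_*')=0$. Given $\eta\in(0,1)$, we decrease $r_*$ so that $|Dg|\le\eta/8$ on $B'_{3r_*}(x_*')$. If $x\in\Gamma\cap B_{r_*}(x_*)$, $r\le r_*$ and $y\in(x+H)\cap B_r(x)$, then
\begin{equation}\label{graph}
(\xi,g(\xi))\in B_{\eta r/2}(y)\quad\text{for all }\xi\in B'_{\eta r/4}(y').
\end{equation}

\subsection{Proof of Theorem~\ref{t:main}}

At each scale around a singular point, we show that either a comparable piece of $\Gamma$ is regular or $E_1$ is halved. Since $E_1$ stays bounded below, the first case must occur at a fixed proportion of the scales.

\begin{proof}[Proof of Theorem~\ref{t:main}]
\setcounter{step}{0}
\begin{step}
With $C,\beta$ as in Theorem~\ref{t:rigid}, fix $\sigma\in(0,1/2)$ such that $C\sigma^\beta\le1/4$. We claim that for each $\theta>0$ there is $\eta\in(0,1)$, depending only on $\theta,d,\lambda,\Lambda$, with the following property. If $G$ is elliptic, and $|G(D^2h)|\le\eta$ and $|h|\le1$ in $B_1$, then either $E_1(h;0,\sigma)\le1/2$, or
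\begin{equation}\label{alt}
\sup_{B_\rho(y)}|h-P|<\theta|D^2P|\rho^2
\end{equation}
for some quadratic $P$ and some $H$-ball $B_\rho(y)$ in $B_1$ with $\rho\ge\eta$.

Otherwise, take counterexamples with $\eta=1/k$ and pass to a limit $h$ by (E1). No $H$-ball and no $P$ satisfy \eqref{alt} for $h$. Theorem~\ref{t:rigid}(ii) then gives $E_1(h;0,\sigma)\le1/4$, while $E_1(h;0,\sigma)\ge1/2$ by continuity. This proves the claim.
\end{step}

\begin{step}
Let $\theta$ be small, to be chosen in terms of $d,\lambda,\Lambda,\omega$, and let $\eta$ be given by Step~1. Choose $M_0=\tau I$ with $F(M_0)=f(x_*)$, and put $\tilde w(x)=w(x)-\frac12x\cdot M_0x$. Decrease $r_*$ so that \eqref{graph} holds and $|f-f(x_*)|\le\eta\theta_0$ in $B_{2r_*}(x_*)$.

Let $x\in\Sigma_{t_*}\cap\Gamma\cap B_{r_*}(x_*)$ and $r\le r_*$. We claim that either
\begin{equation}\label{decay}
E_1(\tilde w;x,\sigma r)\le\tfrac12E_1(\tilde w;x,r),
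\end{equation}
or there is $y\in(x+H)\cap B_r(x)$ with $B_{\eta r/2}(y)\cap\Sigma_{t_*}=\emptyset$.

By \eqref{lower}, $\mu:=E_1(\tilde w;x,r)\ge\theta_0$. Let $\ell$ be an optimal affine function. Step~1 applies to
\[
h=\frac{(\tilde w-\ell)(x+r\,\cdot)}{\mu r^2},\qquad G(N)=\frac{F(M_0+\mu N)-f(x_*)}{\mu}.
\]
If \eqref{decay} fails, we obtain a ball $B_\rho(y)\subset B_r(x)$ with $y\in x+H$ and $\rho\ge\eta r$, and a quadratic $P$ with Hessian $M$, such that
\begin{equation}\label{relflat}
\sup_{B_\rho(y)}|w-P|<\theta|M-M_0|\rho^2 .
\end{equation}
By (E1), $|F(M)-F(M_0)|\le1+C\theta|M-M_0|$. Hence
\[
d\lambda|\tau|\le|F(M_0)-F(0)|\le d\Lambda|M|+1+C\theta|M-M_0| .
\]
Since $|M-M_0|\le|M|+|\tau|$, for small $\theta$ we get $|M-M_0|\le C_1(1+|M|)$ with $C_1$ universal. We also require $C_1\theta\le\theta_0$. Then \eqref{relflat} and Lemma~\ref{l:flat}, in its (F3) form, show that $B_{\rho/2}(y)$ misses $\Sigma_{t_*}$.
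\end{step}

\begin{step}
Let $A\subset\R^{d-1}$ be the projection of $\Sigma_{t_*}\cap\Gamma\cap B_{r_*}(x_*)$, and let $x$ be a point of the latter set. Put $r_j=\sigma^jr_*$ and $\mu_j=E_1(\tilde w;x,r_j)$. We have $\mu_0\le K_0$ with $K_0$ independent of $x$, and $\theta_0\le\mu_{j+1}\le\sigma^{-2}\mu_j$ for all $j$. Let $J_k$ be the number of $j<k$ for which \eqref{decay} fails at $r=r_j$. Then
\[
\theta_0\le\mu_k\le K_0\,2^{-k}(2\sigma^{-2})^{J_k},
\]
so $J_k\ge ck-K$, with $c>0$ universal and $K$ independent of $x$. For each such $j$, Step~2 and \eqref{graph} give a ball $B'_{\eta r_j/4}(y')$ disjoint from $A$, with $|y'-x'|\le r_j$. Lemma~\ref{l:porous} yields $\dim_{\cH}A\le d-1-\eps$, where $\eps$ depends only on $d,\lambda,\Lambda,\omega$. The projection is bi-Lipschitz on the graph, and countably many such neighborhoods cover $\Gamma\cap\Omega_{t_*}$.\qedhere
\end{step}
\end{proof}

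\subsection{Proof of Theorem~\ref{t:second} and Corollary~\ref{c:geom}}

Here Proposition~\ref{p:inf} takes the place of Theorem~\ref{t:rigid}. It says that, for a solution of an elliptic equation, the infimum of $E_2$ over $H$-balls is zero, provided that the supremum is finite or $d=3$.

\begin{proof}[Proof of Theorem~\ref{t:second}]
(a) We first claim that there is $\eta\in(0,1/4)$, depending only on $N,\theta_0,d,\lambda,\Lambda$, with the following property. If $G$ is elliptic, and $|G(D^2h)|\le\eta$ and $|h|\le N$ in $B_1$, then for some $y\in H\cap B_{1/2}$ the ball $B_\eta(y)$ contains no point $z$ satisfying
\[
\theta_0\le E_2(h;z,s)\le N\quad\text{for all }s\in[\eta,1/4].
\]
If not, (E1) gives a limit solution with $\theta_0\le E_2\le N$ on all $H$-balls in $B_{1/4}$. This contradicts Proposition~\ref{p:inf}.

Fix $r_*$ so that \eqref{lower} and \eqref{graph} hold and the oscillation of $f$ on $B_{2r_*}(x_*)$ is at most $\eta$. For $r_0\le r_*$, let $Z$ be the set of $x\in\Sigma_{t_*}\cap\Gamma\cap B_{r_*}(x_*)$ such that $E_2(w;x,s)\le N$ for all $s\le r_0$. Let $x\in Z$ and $r\le r_0$, and let $P$ be optimal for $E_2(w;x,r)$. We apply the claim to $h=(w-P)(x+r\,\cdot)/r^2$ and $G=F(D^2P+\cdot)-f(x)$. By \eqref{scale} and \eqref{lower}, some ball $B_{\eta r}(y)$ with $y\in(x+H)\cap B_r(x)$ misses $Z$. By \eqref{graph}, the projection of $Z$ satisfies the hypothesis of Lemma~\ref{l:porous} at every scale. Thus $\dim_{\cH}Z\le d-1-\eps_N$. The set in the statement is covered by countably many sets $Z$. Taking the union over integers $N$ gives the last assertion of (a).

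\smallskip
(b) There is a universal $\eta\in(0,1/4)$ with the following property. If $G$ is elliptic, and $|G(D^2h)|\le\eta$ and $|h|\le1$ in $B_1\subset\R^3$, then there are $y\in H\cap B_{1/2}$ and $s\in(0,1/4]$ such that $E_2(h;z,s)\le1/2$ for all $z\in B_\eta(y)$. Indeed, by Proposition~\ref{p:inf}, a limit of counterexamples with $\eta\to0$ has $E_2<1/4$ on some $H$-ball in $B_{1/4}$. Continuity then gives a contradiction.

Since $\Sigma_{t_*}$ is closed in $\Omega_{t_*}$, it suffices to rule out $\Gamma\cap B_{r_*}(x_*)\subset\Sigma_{t_*}$. We may assume that \eqref{lower} and \eqref{graph} hold, and that the oscillation of $f$ on $B_{2r_*}(x_*)$ is at most $\eta\theta_0$. Start from $x_0=x_*$ and $r_0=r_*/2$. Suppose that $x_j\in\Gamma\cap B_{r_*}(x_*)$ and $r_j\le r_0$ are given. Then $\mu_j:=E_2(w;x_j,r_j)\ge\theta_0$. Apply the property above to $(w-P_j)(x_j+r_j\,\cdot)/(\mu_jr_j^2)$, with $P_j$ optimal. Together with \eqref{graph}, it gives $x_{j+1}\in\Gamma\cap B_{r_j}(x_j)$ and $r_{j+1}\le r_j/4$ such that $\mu_{j+1}\le\mu_j/2$. All the $x_j$ stay in $B_{r_*}(x_*)$, and $\mu_j\to0$ contradicts \eqref{lower}.
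\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:geom}]
A $(d-1)$-rectifiable set is covered, up to an $\cH^{d-1}$-null set, by countably many $C^1$ hypersurfaces. Thus (a) follows from Theorems~\ref{t:main} and~\ref{t:second}(a).

Let $K$ be relatively closed in a connected open set $U$, purely $(d-1)$-unrectifiable, and of $\sigma$-finite $\cH^{d-1}$ measure. By the Besicovitch--Federer theorem \cite[Theorem~18.1]{Ma}, almost every line misses $K$. If a ball $B\subset U$ were disconnected by $K$, a nonempty open set of lines would meet two components of $B\setminus K$, and hence would meet $K$. So $K$ disconnects no ball. Since $K$ has empty interior, $U\setminus K$ is connected. This gives (b).

For (c), consider a small ball of points that are regular for both $u$ and $\tilde u$. There both functions are $C^3$, by Schauder theory. Their difference therefore solves a linear elliptic equation with Lipschitz coefficients, for which unique continuation holds \cite[Section~17.2]{Ho}. It follows that $K=U\cap\partial W$ lies in the union of the two singular sets, and so is purely unrectifiable. If its measure were $\sigma$-finite, $U\setminus K$ would be connected and hence equal to $W$. This would force $u\equiv\tilde u$.
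\end{proof}

\section{Differentiability on a hyperplane}\label{s:contact}

We first show that, for a function in $\cS$, a one-sided bound along $H$ gives differentiability in all variables.

\begin{prop}\label{p:contact}
Let $v\in\cS(B_1)$ and $\varphi\in C^2(\R^{d-1})$. Suppose that $v(\cdot,0)-\varphi$ has a local maximum at $y'\in B_1'$. Then $v$ is differentiable at $(y',0)$, and its tangential gradient there is $D\varphi(y')$.
\end{prop}

\begin{proof}
After translating and subtracting an affine function of $x'$, we may assume that $y'=0$, $v(0)=0$ and $v(x',0)\le K|x'|^2$ near $0$. Put
\[
\psi(x)=K|x'|^2-\frac{(d-1)\Lambda K}{\lambda}\,x_d^2,\qquad V=v-\psi .
\]
Since $\cP^+(D^2\psi)=0$, we have $\cP^+(D^2V)\ge0$. Also $V\le0$ on $H$ near $0$.

\setcounter{step}{0}
\begin{step}
Applying (E3) on both sides of $H$ gives $V\le C|x_d|$ near $0$. Hence $\sup_{B_{2r}}v\le Cr$ for small $r$. The Harnack inequality for $\sup_{B_{2r}}v-v$, together with $v(0)=0$, gives $|v|\le Cr$ in $B_r$. By the H\"older estimate, every sequence $r_k\to0$ has a subsequence along which $v(r_k\,\cdot)/r_k$ converges locally uniformly to some $v_0\in\cS(\R^d)$. The functions $V(r_k\,\cdot)/r_k$ have the same limit.
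\end{step}

\begin{step}
For small $r$ let $m(r)=\sup_{B_r^+}V/x_d$. This quantity is nondecreasing in $r$, and it is bounded above and below by Step~1. Let $a_+$ be its limit as $r\to0$. Then $v_0\le a_+x_d$ in $\{x_d>0\}$.

Suppose that the inequality is strict at some point $z$, and let $R=4|z|$. The functions
\[
W_k(x)=m(Rr_k)\,x_d-V(r_kx)/r_k
\]
are nonnegative in $B_R^+$ and satisfy $\cP^-(D^2W_k)\le0$. For large $k$, they exceed a fixed positive constant on a fixed ball around $z$. By (E3), $W_k\ge c\,x_d$ in $B^+_{R/2}$, with $c>0$ independent of $k$. This means that $m(Rr_k/2)\le m(Rr_k)-c$, which is impossible because both terms tend to $a_+$. Thus $v_0=a_+x_d$ in $\{x_d\ge0\}$. In the same way, $v_0=a_-x_d$ in $\{x_d\le0\}$, for a number $a_-$ independent of the sequence.
\end{step}

\begin{step}
If $a_+>a_-$, then $\frac12(a_++a_-)x_d+x_d^2$ touches $v_0$ from below at $0$, contradicting $\cP^-(D^2v_0)\le0$. The case $a_+<a_-$ is excluded similarly. So every blow-up equals $a_+x_d$, and $v(x)=a_+x_d+o(|x|)$.\qedhere
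\end{step}
\end{proof}

\begin{cor}\label{c:points}
A function $v\in\cS(B_1)$ is differentiable at some point of $H\cap B_1$. If $v$ is not constant on $H\cap B_1$, the point can be chosen with $Dv\ne0$.
\end{cor}

\begin{proof}
For large $K$, the function $v(x',0)-K|x'|^2$ has a local maximum in $B'_{1/2}$. This gives the first assertion. Suppose next that every $C^2$ function touching $v(\cdot,0)$ from above has zero gradient at the contact point. Then $v(\cdot,0)$ is a viscosity subsolution of $|D'v|\le0$ in $B_1'$, and hence is constant.
\end{proof}

When $v$ is the normal derivative of a solution, differentiability removes one variable from the blow-ups.

\begin{lemma}\label{l:split}
Let $G$ be elliptic and $G(D^2h)=0$ near $y\in H$, and suppose that $\partial_dh$ is differentiable at $y$. Let $r_k\to0$ and $\inf_k\mu_k>0$, and let $P_k$ be polynomials of degree at most two such that
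\[
h_k:=\frac{(h-P_k)(y+r_k\,\cdot)}{\mu_kr_k^2}\quad\text{satisfies }|h_k|\le1\text{ in }B_1 .
\]
Then a subsequence converges locally uniformly in $B_1$ to $Q(x)+z(x')$. Here $Q$ is $x_d$ times an affine function, $|z|\le1$, and $z$ solves an elliptic equation in $B_1'$.
\end{lemma}

\begin{proof}
The function $h_k$ solves the equation for the elliptic operator $G(D^2P_k+\mu_k\,\cdot)/\mu_k$. By (E1) and (E2), a subsequence converges in $C^1_{\rm loc}(B_1)$ to a solution of some elliptic equation $G_\infty(D^2h_\infty)=0$. Differentiability of $\partial_dh$ at $y$ shows that $\partial_dh_k$ is an affine function plus $o(1)/\mu_k$. Hence $\partial_dh_\infty$ is an affine function $\ell$. Put $Q(x)=\int_0^{x_d}\ell(x',s)\,ds$. Then $h_\infty-Q$ is a function $z$ of $x'$ alone, and $z=h_\infty$ on $H$. Testing with functions of $x'$ gives $G_\infty(D^2Q+D^2z\oplus0)=0$. This equation is elliptic in $d-1$ variables, with the same constants.
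\end{proof}

\begin{prop}\label{p:inf}
Let $G$ be elliptic and $G(D^2h)=0$ in $B_1$. Suppose that $E_2(h;x,r)$ is bounded over the $H$-balls $B_r(x)$ in $B_1$, or that $d=3$. Then its infimum over these balls is zero.
\end{prop}

\begin{proof}
Suppose that $E_2\ge\theta>0$ on all $H$-balls. By (E2) and Corollary~\ref{c:points}, $\partial_dh$ is differentiable at some $y\in H\cap B_1$. Write $e(r)=E_2(h;y,r)$.

Assume first that $E_2\le N$ on $H$-balls. Apply Lemma~\ref{l:split} with any $r_k\to0$, with $\mu_k=N$, and with $P_k$ optimal for $e(r_k)$. By \eqref{scale}, the limit $Q+z$ has $E_2\ge\theta/N$ on all $H$-balls in $B_1$. By (E2), $z$ has a quadratic expansion at some $x'$. Then $Q+z$ has one at $(x',0)$, a contradiction.

Assume now that $d=3$. By (E2), there is $s\in(0,1/2)$ such that $E_2(z;0,s)\le1/4$ for every solution of an elliptic equation in $B_1'\subset\R^2$ with $|z|\le1$. Since $e\ge\theta$, there are $r_k\to0$ with $e(sr_k)\ge e(r_k)/2$. Apply Lemma~\ref{l:split} with $\mu_k=e(r_k)$ and with $P_k$ optimal. The limit satisfies
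\[
\tfrac12\le E_2(Q+z;0,s)=E_2(z;0,s)\le\tfrac14,
\]
again a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t:rigid}}\label{s:rigid}

We need one more fact about interior solutions.

\begin{lemma}\label{l:affine}
Let $z$ solve an elliptic equation in a ball. If $z$ has a quadratic expansion with zero Hessian at almost every point, then $z$ is affine.
\end{lemma}

\begin{proof}
By (E1) the operator vanishes at $0$, so $z\in\cS$. Suppose that a quadratic $q$, whose Hessian has a positive eigenvalue, touches $z$ from below at a point $y$. After subtracting a small multiple of $|\cdot-y|^2$ from $q$, we may assume that the contact is strict. For small $\delta>0$, the function $z-q-\delta$ is negative at $y$ and positive on the boundary of a small ball around $y$. It satisfies $\cP^-(D^2(z-q-\delta))\le C$. By the ABP estimate \cite[Theorem~3.2]{CC}, it is touched from below by affine functions on a set of positive measure. At almost every point of this set we get $0\ge D^2q$, which is false. So no such $q$ exists, and $z$ is concave. The same argument applied to $-z$ shows that $z$ is convex.
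\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
Suppose that (i) fails. Then for some $\theta>0$,
\begin{equation}\label{N}
\sup_{B_r(x)}|h-P|\ge\theta|D^2P|r^2\quad\text{for all $H$-balls $B_r(x)$ and all quadratics $P$.}
\end{equation}
This property is preserved when we add an affine function, multiply by a positive constant, dilate about a point of $H$, or take a locally uniform limit. Put $v=\partial_dh\in\cS(B_1)$.

\setcounter{step}{0}
\begin{step}
Let $\tilde h$ satisfy \eqref{N} in a ball centered on $H$, and suppose that
\[
\tilde h(x)=Q(x)+z(x')+o(x_d^2)\quad\text{locally uniformly in }x',
\]
where $Q$ is $x_d$ times an affine function and $z$ solves an elliptic equation. We claim that $Q$ and $z$ are affine.

By (E2), $z$ has a quadratic expansion at almost every $x'$, with some Hessian $N(x')$. Then $\tilde h$ has a quadratic expansion at $(x',0)$, with Hessian $D^2Q+N(x')\oplus0$. Letting $r\to0$ in \eqref{N} shows that this matrix is zero. The tangential block of $D^2Q$ vanishes, so $D^2Q=0$ and $N(x')=0$. Lemma~\ref{l:affine} proves the claim.
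\end{step}

\begin{step}
We claim that $Dv(y)=0$ at every $y\in H\cap B_1$ where $v$ is differentiable.

Suppose that $Dv(y)\neq0$, and write $e(r)=E_1(h;y,r)$. Then $\liminf_{r\to0}e(r)>0$. Otherwise there would be $r_k\to0$ and affine functions $\ell_k$ such that $(h-\ell_k)(y+r_k\,\cdot)/r_k^2\to0$ uniformly in $B_1$. The $x_d$-derivatives of these functions have the form $c_k+Dv(y)\cdot x+o(1)$, and they would tend to zero as distributions. This is impossible.

Consequently there are $r_k\to0$ with $e(r_k/2)\ge e(r_k)/2$ and $\inf_ke(r_k)>0$. Apply Lemma~\ref{l:split} with $\mu_k=e(r_k)$ and with $P_k$ the optimal affine functions. The limit $Q+z$ satisfies \eqref{N}, so it is affine by Step~1. On the other hand, \eqref{scale} gives $E_1(Q+z;0,1/2)\ge1/2$. This contradiction proves the claim.
\end{step}

\begin{step}
By Step~2 and Corollary~\ref{c:points}, $v$ equals a constant $c$ on $H\cap B_1$. Proposition~\ref{p:contact}, with $\varphi\equiv c$, now shows that $v$ is differentiable at every point of $H\cap B_1$. By Step~2 again, $Dv=0$ at all these points.

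By (E2), $|v|\le C$ in $B_{3/4}$. For $y\in H\cap B_{1/2}$, apply (E4) to $v-c$ in the two halves of $B_{1/4}(y)$. Both slopes are zero because $Dv(y)=0$. Taking $y=(x',0)$, we obtain
\[
|v(x)-c|\le C|x_d|^{1+\beta}\quad\text{in }B_{1/2};
\]
for $|x_d|\ge1/8$ this just restates the bound on $v$. Integration in $x_d$ gives, with $z=h(\cdot,0)$,
\begin{equation}\label{trace}
|h(x)-cx_d-z(x')|\le C|x_d|^{2+\beta}\quad\text{in }B_{1/2}.
\end{equation}
\end{step}

\begin{step}
It remains to show that $z$ is affine in $B'_{1/2}$. Let a $C^2$ function $\varphi$ touch $z$ from above at $y'\in B'_{1/2}$, and let $\delta>0$. By \eqref{trace}, the function $\varphi(x')+cx_d+\delta x_d^2$ touches $h$ from above in a neighborhood of $(y',0)$. Letting $\delta\to0$ gives $G(D^2\varphi(y')\oplus0)\ge0$. The argument from below is the same. Thus $z$ solves the elliptic equation $G(D^2z\oplus0)=0$. By \eqref{trace}, Step~1 applies to $h$ in $B_{1/2}$ with $Q=cx_d$, and so $z$ is affine. Now \eqref{trace} is alternative (ii), with $\ell=z+cx_d$. The constants in \eqref{trace} come from (E2) and (E4), so they do not depend on $\theta$.\qedhere
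\end{step}
\end{proof}

\end{document}
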